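\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator\diam{diam}
\DeclareMathOperator\Ent{Ent}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{op}[theorem]{Open problem}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The fractal dimension of the Edwards polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $d\ge 3$, we consider $d$-dimensional Brownian motion on $[0,T]$ penalized by its approximate self-intersection local time, with an arbitrary strength of repulsion. Let $m(r)$ be the supremum over $0\le s\le T<\infty$ of the expected time that the path spends within distance $r$ of its position at time $s$. We prove that the upper growth exponent of $m$ is at least $\frac43$ for $d=3$, at least $\frac{11}{6}$ for $d=4$, and at least $2$ for $d\ge5$. In three dimensions this is the bound $\nu\le\frac34$ for the size exponent. When the exponent is measured by the pointwise density of the path, we obtain $\nu\le\frac23$ for $d=3$ and $\nu\le\frac12$ for $d=4$. The last bound is the conjectured value. We close with some open problems.
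\end{abstract}

\maketitle

\section{Introduction and statement of main results}
\subsection{Main results and motivation}\label{s11}
Fix $d\ge3$, and a bounded, radial Borel function $V:\R^d\to[0,\infty)$ with compact support. Let $\PP_T$ be the law of standard Brownian motion $(X_t;~0\le t\le T)$ in $\R^d$. We study the {\em Edwards polymer} with interaction $V$, that is, the probability measure
\begin{equation}\label{model}
\Q_T:=\frac{e^{-H}}{Z_T}\,\PP_T,\qquad H:=\iint_{0\le s\le t\le T}V(X_t-X_s)\,ds\,dt,\qquad Z_T:=\PP_T[e^{-H}].
\end{equation}
Here and below, square brackets after a measure denote integration.

The main example is $V(x)=\beta\ind(|x|\le\epsilon)$. Then $H/\beta$ is the total mass of the measure $M_{d,\epsilon}$, run up to time $T$, which Evans, Pitman and Tang \cite{EPT} used to find the dimension of the set of durations of Brownian loops. As recalled there, the theory of self-intersection local times was developed in large part for the polymer model of Edwards \cite{Edwards}. The basic question about that model is how the penalization of loops changes the dimension of the path at large scales.

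It is believed that $|X_t-X_s|$ is of order $|t-s|^{\nu}$ under $\Q_T$, so that the polymer looks like a set of dimension $1/\nu$. For $d=3$, Flory's approximation \cite{Flory} is $\nu=\frac35$, and simulations give $\nu\approx0.5876$, see Clisby and D\"unweg \cite{CD}. For $d\ge4$ the prediction is $\nu=\frac12$. Since $\nu$ is not known to exist, we work with the {\em mass function}
\begin{equation}\label{mass}
m(r):=\sup_{0\le s\le T<\infty}\Q_T\left[\int_0^T\ind(|X_t-X_s|\le r)\,dt\right]\in[0,\infty],
\end{equation}
which should be $r^{1/\nu+o(1)}$. For a ballistic path it would be of order $r$. The main theorem of this paper reads as follows.

\begin{theorem}\label{main}
For every $d\ge3$ and every $V$ as above,
\[
\limsup_{r\to\infty}\frac{\log m(r)}{\log r}\ \ge\ D_d:=\min\left(\frac d2-\frac16,\ 2\right).
\]
Explicitly, $D_3=\frac43$, $D_4=\frac{11}6$, and $D_d=2$ for $d\ge5$.
\end{theorem}

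The term $\frac16$ disappears if the mass is measured pointwise. Put $\jb{x}:=\max(1,|x|)$ and
\[
G(x):=\sup_{T>0}\Q_T\left[\int_0^T\ind(|X_t-x|\le1)\,dt\right],
\]
which should be $|x|^{1/\nu-d+o(1)}$.

\begin{theorem}\label{pointwise}
If $D<\min(\frac d2,2)$, then the function $\jb{x}^{d-D}G(x)$ is unbounded on $\R^d$.
\end{theorem}

For $d=4$ the exponent in Theorem \ref{pointwise} is the conjectured one. In terms of displacements, the results take the following form.

\begin{corollary}\label{cor}
Let $\nu>0$ and $C<\infty$.
\begin{enumerate}
\item If $\Q_T[\jb{X_t-X_s}^{-2}]\le C(t-s)^{-2\nu}$ for all $0\le s<t\le T<\infty$, then $\nu\le1/D_d$. In particular, $\nu\le\frac34$ for $d=3$.
\item If $\Q_T(|X_t-x|\le1)\le Ct^{-d\nu}$ for all $x\in\R^d$ and $0<t\le T<\infty$, then $\nu\le\max(\frac2d,\frac12)$. In particular, $\nu\le\frac23$ for $d=3$.
\end{enumerate}
\end{corollary}

Theorems \ref{main} and \ref{pointwise} need no unproved hypothesis and no smallness of $V$. They do not show that $\nu$ exists, and they do not bound $|X_T|$ for each $T$. They also do not cover the limit in which $V$ becomes a Dirac mass.

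The proofs pass through the partition function. Let
\begin{equation}\label{adef}
f:=\lim_{T\to\infty}\frac1T\log Z_T\qquad\mbox{and}\qquad a(T):=\log Z_T-fT.
\end{equation}
It is expected that $a(T)=(\gamma-1+o(1))\log T$, with $\gamma>1$ for $d=3$ and $V$ nontrivial, and with $\gamma=1$ for $d\ge4$. The first half of the argument shows that a thin polymer has $\gamma=1$.

\begin{theorem}\label{thin}
Suppose that $m(r)\le C_0r^D$ for all $r\ge1$, where $D<D_d$. Then there are $C<\infty$ and $\kappa<1$ such that $a(T)\le C(\log T)^\kappa$ for all $T\ge2$.
\end{theorem}

The second half shows that a polymer with $\gamma=1$ is not thin.

\begin{theorem}\label{fold}
Suppose that $a(T)=o(\log T)$. Then for every $b>\max(\frac2d,\frac12)$ there is $c>0$ such that
\[
\Q_T\left(\diam X[0,T]>T^b\right)\le\exp(-T^c)\quad\mbox{for all large}~T.
\]
\end{theorem}

The heuristic behind these results is simple. Two sets of dimension $D<\frac d2$ in general position do not meet. If the polymer had such a dimension, its pieces could be rotated against each other at little cost. It would then behave like a random walk, whose dimension is $2$.

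The difficulty is that adjacent pieces share an endpoint, and are not in general position. A rotation about that point does not change the distances from it, and we do not know how the mass of the polymer is distributed among thin spherical shells. We therefore separate the two pieces by a shorter piece, whose displacement blurs the shells. This creates two new junctions, which we treat in the same way, and so on. Each junction costs a bounded amount of free energy. For $D<D_d$ the duration of the inserted piece can be taken below the square root of that of its neighbors, and then $(\log T)^\kappa$ junctions suffice, with $\kappa<1$. This is the source of the term $\frac16$.

\subsection{Related problems and literature}\label{s12}
We summarize what is known about the size of self-repelling paths. See Madras and Slade \cite{MS} for background on the lattice models.
\begin{itemize}
\item For $d=1$, the Edwards polymer is ballistic and satisfies a central limit theorem, see van der Hofstad et al. \cite{HHK}.
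\item For $d=2$, the model with Dirac interaction was constructed by Varadhan \cite{Varadhan}. For self-avoiding walk on the honeycomb lattice, Krachun and Panagiotis \cite{KP} bounded the displacement after $n$ steps by $O(n/\log n)$, and the exponent $\frac34$ was recently announced in \cite{OpenAI}. These works are specific to that lattice.
\item For $d=3$, the model with Dirac interaction is due to Westwater \cite{Westwater}, see also Bolthausen \cite{Bolthausen}. For self-repelling Brownian motion with a bounded interaction, Chen et al. \cite{CKMX} obtained lower and upper bounds for the radius with exponents $\frac1d$ and $1$. Duminil-Copin and Hammond \cite{DH} proved that self-avoiding walk on $\mathbb{Z}^d$, $d\ge2$, has displacement $o(n)$, and Arik\"ok et al. \cite{APPP} improved this to $n/\exp(c\log^*n)$. All of these bounds are compatible with $\nu=1$. The value $\nu=\frac7{12}$ is claimed in the preprint \cite{Hueter}, but it disagrees with \cite{CD}, and the later literature regards the problem as open.
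\item For $d=4$, logarithmic corrections at weak coupling on the lattice were established by Bauerschmidt et al. \cite{BBS}. For $d\ge5$, Brydges and Spencer \cite{BS} and Hara and Slade \cite{HS} proved diffusive behavior by the lace expansion. These results are far more precise than ours, but they depend on a small parameter or on numerical estimates for a given model.
\end{itemize}

Some of our ingredients are classical. Rotating the path after a given time is the pivot move, see Madras and Sokal \cite{MSo}. A surgery of this type also appears in \cite{DH}. That a bounded number of contacts between two independent polymers implies $\gamma=1$ is a form of the bubble condition, see \cite[Section 1.5]{MS}. The Fourier estimate in Lemma \ref{pairs} (2) follows the approach of Falconer \cite{Falconer} and Mattila \cite{Mattila} to distance sets.

The plan is as follows.
\begin{itemize}
\item Section \ref{s2} collects facts about the free energy and about isotropic measures.
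\item Section \ref{s3} constructs the system of junctions and proves Theorem \ref{thin}.
\item Section \ref{s4} proves Theorem \ref{fold}.
\item Section \ref{s5} deduces Theorems \ref{main} and \ref{pointwise} and Corollary \ref{cor}, and states some open problems.
\end{itemize}

\section{Basic properties of the model}\label{s2}
The letters $C$ and $c$ denote positive constants that may change from line to line. They may depend on $d$, $V$, $C_0$ and the exponents that have been fixed, but not on durations or scales.

\subsection{Concatenation and free energy}
A {\em path} of duration $t$ is a continuous map $w:[0,t]\to\R^d$ with $w_0=0$. Its {\em displacement} is $\Delta w:=w_t$. For the concatenation of paths $w^1,\dots,w^n$ we have
\begin{equation}\label{split}
H(w^1\circ\cdots\circ w^n)=\sum_iH(w^i)+\sum_{i<j}H_{ij},
\end{equation}
where $H_{ij}\ge0$ is the part of the integral in \eqref{model} with $s$ in the $i$-th piece and $t$ in the $j$-th piece. Hence $Z_{S+T}\le Z_SZ_T$. By Jensen's inequality and transience, $e^{-CT}\le Z_T\le1$. It follows that the limit $f$ in \eqref{adef} exists and is finite, and that
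\[
0\le a(T)\le|f|T,\qquad a(T)=o(T).
\]

Call a law $\pi$ on paths of duration $t$ {\em symmetric} if it is invariant under the orthogonal group $O(d)$ and under the reversal $w\mapsto(w_t-w_{t-u};~0\le u\le t)$. The law $\Q_t$ is symmetric. Let $\mu_\pi:=\int_0^t\pi(w_u\in\cdot)\,du$ be the mean occupation measure, and let $\sigma_\pi$ be the law of $\Delta w$. If the $w^i$ are independent with symmetric laws $\pi_i$, then
\begin{equation}\label{meanH}
\E H_{ij}=\int V\,d\left(\mu_{\pi_i}*\sigma_{\pi_{i+1}}*\cdots*\sigma_{\pi_{j-1}}*\mu_{\pi_j}\right).
\end{equation}

For a law $\pi$ on paths of duration $t$, put
\[
\Phi(\pi):=-\Ent(\pi\,|\,\PP_t)-\pi[H]-ft,
\]
where $\Ent$ is relative entropy. The functional $\Phi$ is concave. By the Gibbs variational principle, $\Phi(\pi)\le a(t)$, with equality for $\pi=\Q_t$. Applying this to a concatenation of independent paths with laws $\pi_i$ and durations $t_i$ gives
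\begin{equation}\label{jensen}
a(t_1+\cdots+t_n)\ge\sum_i\Phi(\pi_i)-\sum_{i<j}\E H_{ij}.
\end{equation}

\begin{lemma}\label{doubling}
Let $0\le\kappa<1$. Suppose that for every $T\ge2$ there is $T'\in[2T,2T+CT^{1-c}]$ with $a(T')\ge2a(T)-C(\log T)^\kappa$. Then $a(T)=O((\log T)^\kappa)$ for $T\ge2$.
\end{lemma}

\begin{proof}
Set $T_0:=T$ and $T_{n+1}:=T_n'$. Since $T_n\ge2^n$, the product $\prod_n(1+CT_n^{-c})$ is bounded, and so $T_n\le C2^nT$. By iteration,
\[
a(T)\le2^{-n}a(T_n)+C\sum_{i<n}2^{-i}(\log T_i)^\kappa.
\]
The first term tends to $0$ because $a(T_n)=o(T_n)$, and the second is $O((\log T)^\kappa)$.
\end{proof}

\subsection{Isotropic measures}
A measure on $\R^d$ is {\em isotropic} if it is invariant under $O(d)$. The uniform probability measure $\varsigma_r$ on the sphere of radius $r$ satisfies the standard bound
\begin{equation}\label{sphere}
|\widehat{\varsigma_r}(\xi)|\le C\min\left(1,(r|\xi|)^{-\frac{d-1}2}\right).
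\end{equation}
Therefore every finite isotropic measure $\mu$ satisfies
\begin{equation}\label{decay}
|\widehat\mu(\xi)|\le C|\xi|^{-p}\int\jb{x}^{-p}\mu(dx)\quad\mbox{for}~|\xi|\le1~\mbox{and}~0\le p\le\tfrac{d-1}2.
\end{equation}
There is a Schwartz function $\psi\ge V$ whose Fourier transform is supported in the unit ball. Indeed, take a large multiple of $|\phi|^2$, where $\widehat\phi$ is a smooth probability density supported close enough to $0$. Hence for every finite measure $\mu$,
\begin{equation}\label{lowfreq}
\sup_{y}\int V(x+y)\,\mu(dx)\le C\int_{|\xi|\le1}|\widehat\mu(\xi)|\,d\xi.
\end{equation}

Fix $0<D<\frac d2$ and $C_0<\infty$. We call $\mu$ {\em thin} if it is isotropic and $\mu(B(0,r))\le2C_0r^D$ for all $r\ge1$.

\begin{lemma}\label{frostman}
Let $\mu$ be thin.
\begin{enumerate}
\item $\mu(B(y,r))\le Cr^D$ for all $y\in\R^d$ and $r\ge1$.
\item If $\mu$ has total mass $t\ge1$ and $0<p<D$, then $\int\jb{x}^{-p}\mu(dx)\le Ct^{1-p/D}$.
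\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is clear for $|y|\le2r$. Otherwise $B(0,2|y|)$ contains at least $c(|y|/r)^{d-1}$ disjoint rotated copies of $B(y,r)$. So $\mu(B(y,r))\le C(r/|y|)^{d-1}|y|^D$, and $D\le d-1$.

(2) Sum over dyadic shells up to radius $t^{1/D}$, and use the total mass beyond that radius.
\end{proof}

The next lemma says that sufficiently many independent isotropic steps smooth out a thin measure.

\begin{lemma}\label{smooth}
Let $q>0$. There are $\theta>0$ and an integer $k$, depending only on $d$, $D$ and $q$, with the following property. If $\mu$ is thin, $\tau\ge1$, and $Y_1,\dots,Y_k$ are independent isotropic random vectors with $\E\jb{Y_i}^{-q}\le C\tau^{-q/D}$, then
\[
\sup_y\E\int V(x+y+Y_1+\cdots+Y_k)\,\mu(dx)\le C\tau^{-1-\theta}.
\]
\end{lemma}

\begin{proof}
Since $2D<d$, we can choose $u\in(0,1)$ such that $b:=d-1-D+u>D$. Choose $k$ with $q(k-2)>b$. Condition on the lengths $|Y_i|$, and let $r_1\ge r_2\ge\cdots\ge r_k$ be the numbers $\jb{Y_i}$ in decreasing order. Let $\sigma$ be the conditional law of $\sum_iY_i$, and put $F(z):=\int V(z+x)\,\sigma(dx)$.

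The function $F$ is radial, so $F(z)=\int V\,d(\sigma*\varsigma_{|z|})$. If $F(z)\ne0$, then $|z|\le Cr_1$ and $r_1\le C\max(\jb{z},r_2)$ by the triangle inequality. Thus two of the spheres in the convolution $\sigma*\varsigma_{|z|}$ have a radius $r$ with $\max(1,r)\ge cr_1$. Apply \eqref{decay} to these two with $p=\frac{d-1}2$, and to the sphere corresponding to $r_3$ with $p=u$. By \eqref{lowfreq},
\[
F(z)\le Cr_1^{-(d-1)}r_3^{-u}\int_{|\xi|\le1}|\xi|^{-(d-1)-u}d\xi\le Cr_1^{-(d-1)}r_3^{-u}.
\]
Lemma \ref{frostman} (1) now gives $\int F(x+y)\,\mu(dx)\le Cr_1^{D-d+1}r_3^{-u}\le Cr_3^{-b}$.

Finally, $r_3\le r$ requires $\jb{Y_i}\le r$ for $k-2$ indices. By Markov's inequality and independence, this has probability at most $C(r\tau^{-1/D})^{q(k-2)}$. Hence $\E r_3^{-b}\le C\tau^{-b/D}$, and we take $\theta:=b/D-1$.
\end{proof}

\section{The partition function of a thin polymer}\label{s3}
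In this section we prove Theorem \ref{thin}. We assume throughout that $m(r)\le C_0r^D$ for $r\ge1$, and we may take $D$ as close to $D_d$ as we like. We fix exponents $p,q$ with
\begin{equation}\label{pq}
0<p,q<D,\qquad p,q\le\tfrac{d-1}2,\qquad p+q<d-D,\qquad q>2(D-p).
\end{equation}
For $d=3,4$, assume $D>\frac{d-1}2$, and take $p:=\frac{d-1}2$ and $q\in(2(D-p),\,d-D-p)$. This interval is nonempty exactly when $D<\frac d2-\frac16$, and it lies in $(0,1)$. For $d\ge5$, assume $\frac32<D<2$, and take $p:=D-\frac14$ and $q:=1$. Let $\theta$ and $k$ be given by Lemma \ref{smooth}.

\subsection{Pieces from the interior of a long polymer}
Our junctions will be made of windows cut at random from a much longer polymer. Such a window loses almost no free energy, and its occupation measure is dominated by a measure with nonnegative Fourier transform.

\begin{lemma}\label{bulk}
For every $\tau\ge1$ there are $t\in[\tau,2\tau]$ and a symmetric law $\pi$ on paths of duration $t$ such that
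\begin{enumerate}
\item $\Phi(\pi)\ge-1$,
\item $\pi[\jb{\Delta w}^{-q}]\le C\tau^{-q/D}$,
\item $\mu_\pi\le\Gamma$ for a finite thin measure $\Gamma$ with $\widehat\Gamma\ge0$ and $\int_{|\xi|\le1}\widehat\Gamma(\xi)|\xi|^{-p-q}d\xi\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N:=4\tau+8|f|\tau^2$. For $t\in[\tau,2\tau]$ and $0\le s\le N-t$, let $\pi_{t,s}$ be the law of $(X_{s+u}-X_s;~0\le u\le t)$ under $\Q_N$. The mixture $\pi_t:=\frac1{N-t}\int_0^{N-t}\pi_{t,s}\,ds$ is symmetric because $\Q_N$ is.

For $s\in[0,t)$, consider the intervals $[s+jt,s+(j+1)t]$ contained in $[0,N]$. They leave a time of at most $2t$ uncovered. Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals. Together with \eqref{split}, this gives
\[
0\le a(N)=\Phi(\Q_N)\le\sum_j\Phi(\pi_{t,s+jt})+2|f|t.
\]
Integrating over $s\in[0,t)$ and using concavity, we get $0\le(N-t)\Phi(\pi_t)+2|f|t^2$. So $\pi_t$ satisfies (1) for every $t\in[\tau,2\tau]$.

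Next define
\[
\Gamma:=\frac2N\iint_{[0,N]^2}\Q_N(X_{s'}-X_s\in\cdot)\,ds\,ds'.
\]
Then $\Gamma(B(0,r))\le2m(r)$, so $\Gamma$ is thin. Since $N-t\ge N/2$, we have $\mu_{\pi_t}\le\Gamma$ for each $t$, and also $\int_\tau^{2\tau}\sigma_{\pi_t}\,dt\le\Gamma$. The last measure is therefore thin, and it has mass $\tau$. By Lemma \ref{frostman} (2), some $t\in[\tau,2\tau]$ satisfies (2). We take $\pi:=\pi_t$.

It remains to observe that $\widehat\Gamma(\xi)=\frac2N\Q_N\big[|\int_0^Ne^{i\xi\cdot X_s}ds|^2\big]\ge0$. Hence for $0<\varepsilon\le1$,
\[
\int_{|\xi|\le\varepsilon}\widehat\Gamma(\xi)\,d\xi\le e\int\widehat\Gamma(\xi)e^{-|\xi|^2/\varepsilon^2}d\xi=C\varepsilon^d\int e^{-\varepsilon^2|x|^2/4}\,\Gamma(dx)\le C\varepsilon^{d-D}.
\]
Since $p+q<d-D$, summing over dyadic $\varepsilon$ proves (3).
\end{proof}

A path with the law of Lemma \ref{bulk} is called a {\em link of scale $\tau$}. A path with law $\Q_T$ is called a {\em free piece}. Both have thin mean occupation measures. For a free piece this is the case $s=0$ of \eqref{mass}.

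\begin{lemma}\label{pairs}
Consider a concatenation of independent links and free pieces. Fix $i<j$, and let $u$ be the duration of either the $i$-th or the $j$-th piece.
\begin{enumerate}
\item In all cases, $\E H_{ij}\le Cu$.
\item If both pieces are links and a link of scale $\tau$ lies between them, then $\E H_{ij}\le Cu^{1-p/D}\tau^{-q/D}$.
\item If $k$ links of scale $\tau$ lie between the two pieces, then $\E H_{ij}\le Cu\tau^{-1-\theta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use \eqref{meanH}, and by symmetry we may assume that $\mu_{\pi_i}$ has mass $u$. Part (1) follows from Lemma \ref{frostman} (1) applied to $\mu_{\pi_j}$. Part (3) follows from Lemma \ref{smooth} applied to $\mu_{\pi_j}$, together with Lemma \ref{bulk} (2).

For (2), replace $\mu_{\pi_j}$ by the larger measure $\Gamma$, and apply \eqref{lowfreq}. Let $\sigma$ be the law of the displacement of the intermediate link. By \eqref{decay}, Lemma \ref{frostman} (2) and Lemma \ref{bulk} (2),
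\[
|\widehat{\mu_{\pi_i}}(\xi)|\le Cu^{1-p/D}|\xi|^{-p}\quad\mbox{and}\quad|\widehat\sigma(\xi)|\le C\tau^{-q/D}|\xi|^{-q}\quad\mbox{for}~|\xi|\le1.
\]
The other intermediate pieces contribute factors of modulus at most $1$. Now use Lemma \ref{bulk} (3).
\end{proof}

\subsection{Joining two polymers}
By \eqref{pq}, we can fix $\lambda$ with $2<\lambda<q/(D-p)$. Choose an integer $h$ so large that $\rho:=\lambda^{1/h}<1+\theta$, and put
\[
\tau_j:=2^{\rho^j}\quad\mbox{for}~j\ge0.
\]
Thus $\tau_{j+1}=\tau_j^\rho$ and $\tau_{j+h}=\tau_j^\lambda$.

We describe a sequence of links by a word in the letters $0,1,2,\dots$, where the letter $j$ stands for a link of scale $\tau_j$. Let $\mathcal C_j$ be the empty word for $j<0$, and define recursively
\[
\mathcal C_j:=\mathcal C_{j-h}\ j\ \mathcal C_{j-h}\quad\mbox{for}~j\ge0.
\]
Writing $\mathcal C^k$ for $k$ consecutive copies of $\mathcal C$, put
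\begin{equation}\label{word}
\mathcal W_L:=\mathcal C_0^k\,\mathcal C_1^k\cdots\mathcal C_L^k\ \mathcal C_L^k\cdots\mathcal C_1^k\,\mathcal C_0^k.
\end{equation}
The word $\mathcal C_j$ has fewer than $2^{1+j/h}$ letters, so $\mathcal W_L$ has $M_L\le C2^{L/h}$ letters.

\begin{lemma}\label{words}
The word $\mathcal W_L$ has the following properties.
\begin{enumerate}
\item If $i\ge h$, then a letter $i-h$ lies between any occurrence of $i$ and any other occurrence of a letter $\ge i$.
\item A run of consecutive letters that are all $\le j$ has length at most $C2^{j/h}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each occurrence of $i$ has a copy of $\mathcal C_{i-h}$ on both sides. These copies contain $i-h$ and no letter $\ge i$, which gives (1).

For (2), the words $\mathcal C_l$ with $l\le j$ in \eqref{word} have total length at most $C2^{j/h}$. The run cannot contain a whole word $\mathcal C_l$ with $l>j$, so it meets at most two of these. By induction on $l$, its intersection with such a word lies in a copy of some $\mathcal C_{l'}$ with $l'\le j$.
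\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}]
Given $T\ge2$, let $L\ge0$ be the least integer with $\tau_L^{1+\theta}\ge T$. Then $\tau_L\le2T^{\rho/(1+\theta)}$, so $\rho^L\le C\log T$ and
\begin{equation}\label{count}
M_L\le C(\log T)^\kappa,\qquad\kappa:=\frac{\log2}{\log\lambda}<1.
\end{equation}
Concatenate a free piece of duration $T$, the links described by $\mathcal W_L$, and a second free piece of duration $T$, all independent. The total duration $T'$ satisfies
\[
0\le T'-2T\le2M_L\tau_L\le CT^{1-c}.
\]
We split the mean interaction into three parts.

\medskip\noindent
{\bf Case 1}: two links. Fix a link with letter $i$, and consider the other links with letter $\ge i$. For each of them, let $j$ be the largest letter strictly between the two, with $j:=-1$ if they are adjacent. By Lemma \ref{words} (1), $i\le j+h$. If $j=-1$, then Lemma \ref{pairs} (1) bounds the mean interaction by a constant. If $j\ge0$, then the fixed link has duration at most $2\tau_j^\lambda$, and Lemma \ref{pairs} (2) gives the bound
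\[
C\tau_j^{(\lambda(D-p)-q)/D}=C\tau_j^{-c}.
\]
By Lemma \ref{words} (2), at most $C2^{j/h}$ links correspond to a given $j$. The series $\sum_j2^{j/h}\tau_j^{-c}$ converges. Summing over the fixed link, we see that the pairs of links contribute at most $CM_L$.

\medskip\noindent
{\bf Case 2}: a link and a free piece. Let $l\ge1$. The two factors $\mathcal C_l^k$ in \eqref{word} contain at most $C2^{l/h}$ links. Each of these has duration at most $2\tau_{l-1}^\rho$, and is separated from both free pieces by $k$ links of scale $\tau_{l-1}$. We use Lemma \ref{pairs} (3) for them, and Lemma \ref{pairs} (1) for $l=0$. The total is at most
\[
C+C\sum_{l\ge1}2^{l/h}\tau_{l-1}^{\rho-1-\theta}\le C.
\]

\medskip\noindent
{\bf Case 3}: the two free pieces. By Lemma \ref{pairs} (3), their mean interaction is at most $CT\tau_L^{-1-\theta}\le C$.

\medskip
Now \eqref{jensen} and Lemma \ref{bulk} (1) give $a(T')\ge2a(T)-CM_L$. The theorem follows from \eqref{count} and Lemma \ref{doubling}.
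\end{proof}

\begin{rem}\label{twocases}
The proof uses the expectation in \eqref{mass} only for $s=0$ and for $s$ uniformly distributed on $[0,T]$. Theorems \ref{main} and \ref{thin} therefore hold with the supremum over $s$ replaced by the maximum of these two choices.
\end{rem}

\section{The diameter of the polymer when $\gamma=1$}\label{s4}
In this section we prove Theorem \ref{fold}. We make no assumption on $m$. The hypothesis is that
\[
A=A(T):=\sup_{0<t\le T}e^{a(t)}=T^{o(1)}.
\]
Call an exponent $b$ {\em admissible} if there is $c>0$ such that $\Q_T(\diam X[0,T]>T^b)\le\exp(-T^c)$ for all large $T$. Since $\Q_T\le e^{|f|T}\PP_T$, the exponent $2$ is admissible. The theorem then follows by applying the next proposition finitely many times.

\begin{proposition}\label{step}
For every $b_0>\max(\frac2d,\frac12)$ there is $\delta>0$ such that, if $b\ge b_0$ is admissible, then $\max(b_0,b-\delta)$ is admissible.
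\end{proposition}

Fix $\eta\in(0,1)$ with $\frac2d+2\eta<b_0$, and put
\[
\delta:=\frac\eta8\Big(b_0-\frac12\Big),\qquad K:=\lceil T^{\eta/2}\rceil,\qquad t:=\frac TK,\qquad\ell:=T^{\frac2d+\eta}.
\]
In the rest of the section $b\ge b_0$ is admissible and $T$ is large.

\subsection{Removing distant interactions}
Divide a path of duration $jt$ into $j$ {\em blocks} of duration $t$. A block is {\em long} if its displacement has length at least $\ell$. A pair of blocks is {\em screened} if at least four long blocks lie strictly between them. Let $H^*$ be obtained from \eqref{split} by deleting the terms of all screened pairs, and define
\[
W_j:=e^{-fjt}e^{-H^*}\,\PP_{jt}.
\]
Write $|W_j|$ for the total mass, with $|W_0|:=1$. Whether a pair is screened depends only on the blocks between its members. Hence, for paths $\omega,\omega'$ made of whole blocks,
\[
U(\omega,\omega'):=H^*(\omega\circ\omega')-H^*(\omega)-H^*(\omega')\ge0.
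\]
Using this and $Z_T\ge e^{fT}$, we obtain
\begin{equation}\label{cut}
W_{j+j'}\le W_j\otimes W_{j'},\qquad W_1=e^{a(t)}\Q_t,\qquad\Q_T\le W_K.
\end{equation}

\begin{lemma}\label{screen}
For $0\le j\le K$, $|W_j|\le2A$.
\end{lemma}

\begin{proof}
We argue by induction on $j$. Since $1-e^{-x}\le x$,
\[
e^{-H^*}\le e^{-H}+e^{-H^*}\sum_{i<l_1<l_2<l_3<l_4<i'}H_{ii'}\,\ind(\mbox{blocks}~l_1,\dots,l_4~\mbox{are long}).
\]
The first term contributes $e^{a(jt)}\le A$ to $|W_j|$. For a term of the sum, cut the path at both ends of the blocks $l_1,\dots,l_4$. This gives nine parts, some possibly empty, each with fewer than $j$ blocks. By \eqref{cut} and the induction hypothesis, $W_j$ is bounded by a product measure of mass at most $(2A)^9$.

Under the normalized product measure, the displacements $Y_1,\dots,Y_4$ of the four blocks are isotropic, and independent of each other and of the other five parts. Condition on those parts and on the lengths $|Y_n|\ge\ell$. By \eqref{sphere} and \eqref{lowfreq}, the conditional mean of $H_{ii'}$ is at most
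\[
t^2\sup_y\E V(y+Y_1+\cdots+Y_4)\le Ct^2\int\min\left(1,(\ell|\xi|)^{-2(d-1)}\right)d\xi\le Ct^2\ell^{-d},
\]
since $2(d-1)>d$. Therefore
\[
|W_j|\le A+CK^6t^2\ell^{-d}(2A)^9\le A+T^{(2-d)\eta+o(1)}\le2A.\qedhere
\]
\end{proof}

\subsection{Pivoting at the joints}
Let $w$ be a path of duration $T$. Its {\em joints} are the terminal times of its $4$th, $8$th, $12$th, \dots\ long blocks, the time $T$ being excluded. They divide $w$ into {\em segments} $\omega^0,\dots,\omega^J$, each with at most four long blocks. Two blocks that are separated by a whole segment are screened. Hence
\begin{equation}\label{nn}
H^*(w)=\sum_{i=0}^JH^*(\omega^i)+\sum_{i=1}^JU(\omega^{i-1},\omega^i).
\end{equation}
Let $dg$ be the Haar probability measure on $O(d)$. The {\em flexibility} of the $i$-th joint is
\[
z_i:=\int e^{-U(\omega^{i-1},\,g\omega^i)}\,dg\in(0,1].
\]
For $\mathbf g=(g_0,\dots,g_J)\in O(d)^{J+1}$, put
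\[
w^{\mathbf g}:=(g_0\omega^0)\circ(g_0g_1\omega^1)\circ\cdots\circ(g_0\cdots g_J\omega^J).
\]
Call a function of $w$ {\em invariant} if it takes the same value at every $w^{\mathbf g}$. The set of indices of long blocks is invariant, and so are the $z_i$ and
\[
\Psi(w):=\exp\Big(-fT-\sum_iH^*(\omega^i)\Big).
\]
Given $w$, let $\mathsf P_w$ be the law under which $g_0,\dots,g_J$ are independent, $g_0$ is uniform, and $g_i$ has density $z_i^{-1}e^{-U(\omega^{i-1},\,g\omega^i)}$ for $i\ge1$.

\begin{lemma}\label{resample}
For measurable $F\ge0$, put $\overline F(w):=\mathsf P_w[F(w^{\mathbf g})]$. Then
\[
W_K[F]=\PP_T\Big[\Psi\,\overline F\prod_{i=1}^Jz_i\Big]=W_K[\overline F].
\]
\end{lemma}

\begin{proof}
Work on the event that the long blocks have given indices. There the joints are deterministic, and $w\mapsto w^{\mathbf g}$ preserves Wiener measure. Make this substitution and integrate over $\mathbf g$. Since $U$ is unchanged when both arguments are rotated together, \eqref{nn} gives
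\[
W_K[F]=\PP_T\Big[\Psi(w)\int F(w^{\mathbf g})\prod_{i=1}^Je^{-U(\omega^{i-1},\,g_i\omega^i)}\,d\mathbf g\Big].
\]
This is the first equality. The inner integral is the average of a fixed function over independent uniform rotations of the segments, so it is invariant. Thus $\overline F$ is invariant, and the first equality applied to $\overline F$ gives the second.
\end{proof}

We now show that the joints cannot be stiff for long. The {\em extent} of a run of consecutive joints is the number of multiples of $t$ from its first joint to its last, both included. Call $w$ {\em regular} if
\begin{enumerate}
\item[(R1)] every block has diameter at most $t^b$, and
\item[(R2)] every run of $n$ consecutive joints with extent $S$ and with $\sum z_i\le2$ satisfies $n\le T^\delta\sqrt S$.
\end{enumerate}

\begin{lemma}\label{regular}
$W_K(w~\mbox{is not regular})\le\exp(-T^c)$.
\end{lemma}

\begin{proof}
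By \eqref{cut}, Lemma \ref{screen} and the admissibility of $b$, the paths violating (R1) have mass at most $4KA^3\exp(-t^c)$. Note that $t\ge\frac12\sqrt T$.

For (R2), fix $n$ multiples of $t$. Let $E$ be the invariant event that they are consecutive joints whose flexibilities have sum at most $2$. On $E$, the product of these flexibilities is at most $(2/n)^n$. By Lemma \ref{resample},
\[
W_K(E)\le\Big(\frac2n\Big)^n\,\PP_T\Big[\Psi\,\ind_E\prod\nolimits'z_i\Big],
\]
where $\prod'$ runs over the other joints. Repeat the computation of Lemma \ref{resample} with the terms $U$ of the $n$ fixed joints removed from \eqref{nn}. It shows that the last expectation is the mass of $E$ under the product of the measures $W_j$ of the $n+1$ parts into which these joints cut the path. By Lemma \ref{screen}, it is at most $(2A)^{n+1}$.

There are at most $K^3$ choices for $n$, $S$ and the first joint, and then at most $\binom Sn\le(eS/n)^n$ choices for the run. So the paths violating (R2) have mass at most
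\[
2AK^3\max_{S\ge1,\ n>T^\delta\sqrt S}\Big(\frac{4eAS}{n^2}\Big)^n\le2AK^3\left(4eAT^{-2\delta}\right)^{T^\delta}.\qedhere
\]
\end{proof}

\begin{lemma}\label{azuma}
If $w$ is regular, then
\[
\mathsf P_w\left(\diam w^{\mathbf g}>2K\ell+4T^{2\delta}\sqrt K\,t^b\right)\le2dK\exp(-cT^{2\delta}).
\]
\end{lemma}

\begin{proof}
Write $\mathsf E$ for expectation under $\mathsf P_w$. Let $x,y$ be unit vectors. Since $d\ge3$, the scalar product $gx\cdot y$ has under Haar measure a density on $[-1,1]$ bounded by a constant $C_d$. For $i\ge1$, the density of $g_i$ is at most $1/z_i$. Thus $g_ix\cdot y\le1-z_i/(2C_d)$ with probability at least $\frac12$, and in operator norm
\begin{equation}\label{contract}
\|\mathsf Eg_i\|\le1-\frac{z_i}{4C_d}\le e^{-cz_i}.
\end{equation}

Because $z_i\le1$, we can partition $\{1,\dots,J\}$ into consecutive groups $I_1,\dots,I_N$ such that the sum of the $z_i$ is at most $2$ in every group, and at least $1$ in every group but the last. Put $I_0:=\{0\}$ and $n_\alpha:=|I_\alpha|$. The extents of the groups add up to at most $K$, so (R2) gives
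\begin{equation}\label{squares}
\sum_{\alpha=0}^Nn_\alpha^2\le1+T^{2\delta}K.
\end{equation}
Let $R_\alpha$ be the ordered product of the $g_i$ with $i\in I_\alpha$. These matrices are independent. By \eqref{contract}, $\|\mathsf ER_\alpha\|\le e^{-c}$ for $1\le\alpha<N$.

Fix $j\le K$, and let $Y$ be the sum of the displacements of the long blocks among the first $j$ blocks of $w^{\mathbf g}$. Then
\[
Y=\sum_{\beta=0}^NR_0\cdots R_{\beta-1}\,v_\beta,
\]
where $v_\beta$ depends only on $(g_i;~i\in I_\beta)$, and $|v_\beta|\le4n_\beta t^b$ by (R1). Since $g_0$ is uniform, $\mathsf EY=0$.

Reveal the groups in order. Once the groups up to $\alpha$ are known, the conditional mean of a term with $\beta>\alpha$ is
\[
R_0\cdots R_\alpha(\mathsf ER_{\alpha+1})\cdots(\mathsf ER_{\beta-1})\,\mathsf Ev_\beta.
\]
Therefore revealing the group $\alpha$ changes the conditional mean of $Y$ by at most
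\[
Ct^b\sum_{\beta\ge\alpha}e^{-c(\beta-\alpha)}n_\beta.
\]
By Young's inequality and \eqref{squares}, the squares of these bounds add up to at most $CT^{2\delta}Kt^{2b}$. The Azuma--Hoeffding inequality, applied to each coordinate, gives
\[
\mathsf P_w\left(|Y|>T^{2\delta}\sqrt K\,t^b\right)\le2d\exp(-cT^{2\delta}).
\]
Take a union bound over $j$. The blocks that are not long contribute at most $K\ell$ to any position, and an incomplete block contributes at most $t^b$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
We have $K\ell\le2T^{\frac2d+\frac{3\eta}2}=o(T^{b_0})$, and $\sqrt K\,t^b=T^bK^{\frac12-b}\le T^{b-4\delta}$. So the threshold in Lemma \ref{azuma} is smaller than $T^{b'}$, where $b':=\max(b_0,b-\delta)$. By \eqref{cut} and Lemmas \ref{screen}--\ref{azuma},
\[
\Q_T\big(\diam X[0,T]>T^{b'}\big)\le\int\mathsf P_w\big(\diam w^{\mathbf g}>T^{b'}\big)\,W_K(dw)\le\exp(-T^c)+4dAK\exp(-cT^{2\delta}).
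\]
Hence $b'$ is admissible. This also completes the proof of Theorem \ref{fold}.
\end{proof}

\section{The size exponent}\label{s5}
\subsection{Proofs of the main results}
Put $b_*:=\max(\frac2d,\frac12)$. By Theorem \ref{fold}, if $a(T)=o(\log T)$ and $b>b_*$, then
\begin{equation}\label{confined}
\Q_T\left(X[0,T]\subset B(0,T^b)\right)\ge\tfrac12\quad\mbox{for all large}~T.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the theorem fails. Since $m$ is nondecreasing, there are $C_0<\infty$ and $0<D<D_d$ such that $m(r)\le C_0r^D$ for all $r\ge1$. By Theorem \ref{thin}, $a(T)=o(\log T)$. As $D_d\le1/b_*$, we can choose $b\in(b_*,1/D)$. Then \eqref{confined} gives
\[
\tfrac12T\le m(T^b)\le C_0T^{bD}
\]
for all large $T$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pointwise}]
Suppose that $G(x)\le C\jb{x}^{D-d}$, where we may assume $0<D<1/b_*$. Concatenate two independent paths with law $\Q_T$, and write $\mu:=\mu_{\Q_T}$. By \eqref{meanH} and a covering by unit balls,
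\[
\E H_{12}=\iint V(x+y)\,\mu(dx)\mu(dy)\le C\int\jb{x}^{2D-2d}dx<\infty,
\]
uniformly in $T$, since $2D<d$. So $a(2T)\ge2a(T)-C$ by \eqref{jensen}, and $a$ is bounded by Lemma \ref{doubling}. For $b\in(b_*,1/D)$, \eqref{confined} gives $\frac12T\le\mu(B(0,T^b))\le CT^{bD}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) We may assume $\nu>\frac12$. By Markov's inequality, for $r\ge1$,
\[
m(r)\le2\int_0^\infty\min(1,Cr^2u^{-2\nu})\,du\le Cr^{1/\nu}.
\]
So $1/\nu\ge D_d$ by Theorem \ref{main}.

(2) Suppose that $\nu>b_*$, so that $d\nu>2$. For two independent paths with law $\Q_T$,
\[
\E H_{12}\le C\iint_{[0,\infty)^2}\max(1,s,t)^{-d\nu}\,ds\,dt<\infty.
\]
As before, $a$ is bounded. For $b\in(b_*,\nu)$, \eqref{confined} shows that some unit ball contains $X_T$ with probability at least $cT^{-db}$. This contradicts the hypothesis for large $T$.
\end{proof}

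\subsection{Some open problems}
The gap between Theorems \ref{main} and \ref{pointwise} is due to the possibility that the polymer concentrates on thin spherical shells around its own points.

\begin{op}
Does Theorem \ref{main} hold with $\frac d2$ in place of $D_d$ for $d=3,4$?
\end{op}

The proof of Theorem \ref{thin} uses thinness at all scales at once, which is why Theorem \ref{main} involves an upper limit.

\begin{op}
For $d=3$, can the upper limit in Theorem \ref{main} be replaced by a lower limit? Is $\Q_T[|X_T|]\le T^{3/4+o(1)}$?
\end{op}

Our arguments rely on the boundedness of $V$, and on invariance under all rotations.

\begin{op}
Prove the analogue of Theorem \ref{main} for Westwater's measure, and for self-avoiding walk on $\mathbb{Z}^3$.
\end{op}

\end{document}
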